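\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,parskip}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\NLS}{\textsf{NLS}}
\newcommand{\mc}{\mathcal}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\title{Long-time Behavior of the NLS Hierarchy\\ with Asymmetric Nonzero Boundary Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

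\begin{document}
\maketitle

\begin{abstract}
We determine the long-time behavior of every equation in the defocusing \NLS{} hierarchy for data that approach two different waves as $x\to\pm\infty$. These may be plane waves, finite-gap potentials or arbitrary smooth periodic functions. The perturbation lies in the unweighted space $H^\infty$. It may have any size, and no spectral assumption is made.

We prove that the solution is bounded uniformly in time and that all its local limits are reflectionless. Up to isolated points, the spectrum of a limit is given by an obstacle problem which involves only the direction in space-time and the spectra of the two waves. For finite-gap waves the band edges obey the self-similar Whitham relations. The rarefaction waves and dispersive shock waves of modulation theory therefore attract all such data, and each isolated eigenvalue produces a soliton whose velocity we identify.

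The proof uses potential theory for the transfer matrix of the Lax pair and a local form of an argument of Breimesser, Pearson and Remling.
\end{abstract}
\noindent{\sl Keywords:} NLS hierarchy, step-like data, dispersive shock waves, Whitham equations, reflectionless potentials

\noindent{\sl AMS Subject Classification (2020):} 35Q55, 35B40, 37K10, 37K40, 34L40

\tableofcontents

\section{Introduction}
We study the defocusing nonlinear Schr\"odinger equation
\begin{equation*}\tag{\NLS}\label{NLS}
 iq_t+q_{xx}=2|q|^2q,
\end{equation*}
together with the higher equations of its hierarchy, for smooth initial data $q_0$ with the asymmetric boundary condition
\begin{equation*}\tag{\textsf{ABC}}\label{ABC}
 q_0-b_\pm\in H^\infty(\R_\pm)=\bigcap_{N}H^N(\R_\pm).
\end{equation*}
Here $b_-$ and $b_+$ are two prescribed waves, for instance plane waves with unrelated amplitudes and wave numbers.

X. Liao and R. Wegner \cite{LW} proved that the hierarchy is globally well-posed in weighted Sobolev spaces when $b_\pm$ are constants of modulus one. They name unequal moduli as a setting in which their scattering analysis could be useful. In that setting the jump between $b_-$ and $b_+$ breaks up into waves of size one, which fill a region of width comparable to $t$. Our aim is to identify these waves for all data and all flows. We first fix the terminology and review what is known.

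\textbf{The Lax operator and the hierarchy.}
For a bounded continuous function $q$ consider the self-adjoint operator $L_q=i\left(\begin{smallmatrix}\partial_x&-q\\ \bar q&-\partial_x\end{smallmatrix}\right)$. The equation $L_q\psi=\la\psi$ reads
\[
 \psi_x=U\psi,\qquad U=-i\la\sigma_3+Q,\qquad Q=\begin{pmatrix}0&q\\ \bar q&0\end{pmatrix}.
\]
For $\Imag\la>0$ the solutions that are square integrable at $+\infty$ are proportional at each $x$ to $(s_+(x,\la),1)^T$. Those square integrable at $-\infty$ are proportional to $(1,s_-(x,\la))^T$. The Weyl functions $s_\pm$ take values in the open unit disc. Set
\[
 S=\begin{pmatrix}1&s_+\\ s_-&1\end{pmatrix},\qquad G=S\sigma_3S^{-1}.
\]
For smooth $q$ the matrix $G$ has a formal expansion $\sum_{j\ge0}G_j\la^{-j}$, where $G_0=\sigma_3$ and the $G_j$ are polynomials in $q$, $\bar q$ and their derivatives. Each real polynomial $p(\la)=\sum_{m=0}^np_m\la^m$ defines an equation
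\begin{equation*}\tag{$\NLS_p$}\label{NLSp}
 Q_t=-\Big[\sigma_3,\sum_{m=0}^np_mG_{m+1}\Big].
\end{equation*}
The choice $p=\frac12(2\la)^n$ gives the $n$-th equation of the hierarchy. In particular $p=2\la^2$ gives \eqref{NLS}, and $p=2\la^2-1$ gives the Gross-Pitaevskii equation. We call a solution \emph{regular} if it is smooth and each of its $x$-derivatives, of order zero or more, is bounded on every strip $[-T,T]\times\R$.

\textbf{Reflectionless potentials and backgrounds.}
A potential is \emph{reflectionless} on a set $\Sigma\subset\R$ if the boundary values of its Weyl functions satisfy $s_+=\overline{s_-}$ almost everywhere on $\Sigma$. We write $\mc T(\Sigma)$ for the set of bounded continuous potentials that have spectrum $\Sigma$ and are reflectionless on it.

If $\Sigma$ is the complement of $g$ bounded open gaps with disjoint closures, then $\mc T(\Sigma)$ is the $g$-dimensional torus of finite-gap potentials \cite{DJ,GH}. For $g=0$ it contains only the zero function. For the single gap $(-\frac k2-A,-\frac k2+A)$ it consists of the plane waves $Ae^{i(kx+\gamma)}$, and for $g=2$ it consists of cnoidal waves.

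\begin{definition}[Backgrounds]
A \emph{background} is an element of $\mc T(\Sigma)$, where $\Sigma$ is closed and has no isolated points, at most $O(\Lambda)$ gaps of $\Sigma$ meet $[-\Lambda,\Lambda]$ for $\Lambda\ge1$, and $\int_{\R\setminus\Sigma}|\la|^N\dd\la<\infty$ for all $N$.
\end{definition}
Finite-gap potentials are backgrounds, and so is every smooth periodic function (see \cite{GK}).

\textbf{The prediction of modulation theory.}
G. B. Whitham \cite{Whitham} described slowly modulated waves by averaged equations, and A. V. Gurevich and L. P. Pitaevskii \cite{GP} used these to describe the decay of a step. The prediction is that near the ray $x=\xi t$ the solution looks like a finite-gap potential. Its band edges should depend only on $\xi$ and on the two end states, and should solve the Whitham equations \cite{FFM,FL}. For \eqref{NLS} with plane waves the resulting rarefaction waves and dispersive shock waves were classified in \cite{GKr,EGGK}. We refer to \cite{Bikbaev} for finite-gap end states in the KdV equation, to \cite{SHE} for solitons crossing such waves, and to the survey \cite{EH}.

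\textbf{Rigorous results.}
For \eqref{NLS} the prediction has been confirmed by Riemann-Hilbert analysis. R. Jenkins \cite{Jenkins} and D.-S. Wang and P. Yan \cite{WY} treated exact steps between plane waves. Further step-like data and the transition regions are studied in \cite{FLQ,FWZ}, and the symmetric case with weighted data in \cite{CJ}. These works give phases and error terms. They need explicit or well-localized data, for which the scattering data are regular. For the zero boundary condition, X. Chen \cite{Chen} recently obtained asymptotics without weights. Weak semiclassical limits of the hierarchy were studied in \cite{JLM}, following \cite{LL}.

Global solutions for smooth bounded data were constructed by S. Kotani, Y. Wang, J. Xu and S. Zhang \cite{KWXZ}, see also \cite{Zhang}. We know of no result on the long-time behavior under \eqref{ABC} without additional decay, even for \eqref{NLS} with two different plane waves. Such data may have infinitely many eigenvalues and embedded singular spectrum, and Jost solutions need not exist.

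\subsection{Main result}
Fix backgrounds $b_\pm$ with spectra $\Sigma_\pm$.

\begin{definition}[Obstacle problem]
Let $P$ be a real polynomial. A continuous function $u:\C\to\R$ with $u(\bar\la)=u(\la)$ solves the \emph{obstacle problem for $P$} if the following hold.
\begin{enumerate}[(O1)]
 \item $u\le0$ on $\Sigma_+$, and $u$ is superharmonic on $\C\setminus\Sigma_+$.
 \item $u\ge0$ on $\Sigma_-$, and $u$ is subharmonic on $\C\setminus\Sigma_-$.
 \item $u$ is harmonic on $\{u\ne0\}$.
 \item $u$ grows at most polynomially, and $u-\Imag P\to0$ along every ray from the origin in the open upper half-plane.
\end{enumerate}
\end{definition}
Theorem \ref{thm:obstacle} below gives a unique solution $u_P$ for each nonconstant $P$. We define
\[
 \Sigma(P)=\operatorname{supp}\Delta u_P\subset\R,\qquad
 F(P)=\{\la\in\spec L_{q_0}\setminus\Sigma(P):u_P(\la)=0\}.
\]
The set $\Sigma(P)$ depends only on $P$ and $\Sigma_\pm$, and $F(P)$ is locally finite. Limits and distances of potentials are taken in $C^\infty_{\mathrm{loc}}(\R)$.

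\begin{theorem}[Long-time behavior of the \NLS{} hierarchy]\label{thm:main}
Let $q_0$ be smooth and satisfy \eqref{ABC}. Let $p$ be a real polynomial of degree $n\ge2$, and write $P_\xi=p+\xi\la$.
\begin{enumerate}[(i)]
 \item Equation \eqref{NLSp} has a unique regular solution with $q(0)=q_0$, and $\sup_{t,x}|\partial_x^jq(t,x)|<\infty$ for every $j\ge0$. In particular the translates $q(t,x+\cdot)$ form a precompact set.
 \item Let $T_k=|t_k|+|x_k|\to\infty$ and $(t_k,x_k)/T_k\to(\tau,\xi)$, and set $P=\tau p+\xi\la$. Every limit point $q_\infty$ of $q(t_k,x_k+\cdot)$ is reflectionless on $\Sigma(P)$, and
 \[
  \Sigma(P)\subset\spec L_{q_\infty}\subset\Sigma(P)\cup F(P).
 \]
 \item For all but countably many $\xi\in\R$ the set $F(P_\xi)$ is empty. For these $\xi$, and any path with $x(t)/t\to\xi$,
 \[
  \lim_{t\to\infty}\dist\big(q(t,x(t)+\cdot),\,\mc T(\Sigma(P_\xi))\big)=0.
 \]
 \item For each eigenvalue $\la_*\notin\Sigma_+\cup\Sigma_-$ of $L_{q_0}$ there is exactly one $\xi_*$ with $u_{P_{\xi_*}}(\la_*)=0$. There is a path $x_*(t)=\xi_*t+o(t)$ such that every limit point of $q(t,x_*(t)+\cdot)$ as $t\to\infty$ has $\la_*$ as an isolated eigenvalue.
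\end{enumerate}
\end{theorem}

\begin{remark}[On the meaning]
Part (ii) covers every way of going to infinity, including the edges of the oscillatory zones. An isolated eigenvalue of a reflectionless limit is a soliton on top of the wave described by $\Sigma(P)$. The solution thus resolves into a modulated wave that does not depend on the perturbation, solitons, and a remainder that vanishes locally uniformly. In the setting of \cite{LW} we have $\Sigma(P)=\R\setminus(-1,1)$ for all $P$, so that only constants and dark multi-solitons occur as limits.
\end{remark}

\begin{remark}[On what is not proved]
We obtain no rate of convergence, and we do not locate the solution on the torus $\mc T(\Sigma(P_\xi))$. For the data that they cover, the Riemann-Hilbert results above are more precise. We have also not tried to lower the regularity of the data.
\end{remark}

\subsection{Organization of the paper and further results}

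\subsubsection{Section 2: Weyl functions and global flows}
The modulus $\rho$ of the generalized reflection coefficient of C. Remling \cite{Remling2} is conserved, and its moments control all derivatives of $q$. This is a variant of the trace formulas in \cite{Craig,CG}. Existence and uniqueness of smooth solutions are essentially known \cite{KWXZ,Zhang}. We include a short proof because we need bounds that are uniform in time. It uses the commuting flows of R. Killip and M. Vi\c{s}an \cite{KV} and the comparison of transfer matrices in \cite{Zhang}. The spectral properties of the data follow from a local estimate in the spirit of P. Deift and R. Killip \cite{DK}, proved in Appendix \ref{app}.

\subsubsection{Section 3: The obstacle problem}
We show that the exponential growth rate of the Weyl solutions between $(0,0)$ and $(t_k,x_k)$ converges to $\pm u_P$. Variational problems of this type go back to \cite{LL}, and squaring the derivative to find the band structure is familiar from \cite{DKM}.

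To state the result of this section, let $\Sigma$ have gaps $(\la_{2i-1},\la_{2i})$, $1\le i\le g$, and put $W=\prod_{i=1}^{2g}(\la-\la_i)$. For a real polynomial $f$ let $N_f$ be the polynomial such that $N_f/\sqrt W=f'+O(\la^{-2})$ at infinity and $N_f/\sqrt W$ has integral zero over each gap. The Whitham equations for \eqref{NLSp} are $\partial_t\la_i+v_i\partial_x\la_i=0$, with speeds $v_i=-N_p(\la_i)/N_\la(\la_i)$.

\begin{theorem}[Structure of the obstacle problem]\label{thm:obstacle}
The following hold.
\begin{enumerate}[(i)]
 \item For each nonconstant $P$ the obstacle problem has exactly one solution. The set $\Sigma(P)$ is a locally finite union of nondegenerate intervals. It contains the interior of $\Sigma_+\cap\Sigma_-$ and lies in $\Sigma_+\cup\Sigma_-$. The real zeros of $u_P$ outside $\Sigma(P)$ form a locally finite set.
 \item If $\Sigma_\pm$ have $g_\pm<\infty$ gaps, then $\Sigma(P_\xi)$ has $g\le g_++g_-+\frac{n-1}2$ gaps. Each of its edges $\la_i$ is an edge of $\Sigma_+$ or $\Sigma_-$, or satisfies $v_i=\xi$.
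\end{enumerate}
\end{theorem}
The alternative in (ii) is the algebraic form of the self-similar Whitham equations $(v_i-\xi)\,\partial_\xi\la_i=0$. For \eqref{NLS} with plane waves we get $g\le2$, so the local state is zero, a plane wave or a cnoidal wave.

\subsubsection{Section 4: Local limits}
By a theorem of Remling \cite{Remling1}, based on work of S. V. Breimesser and D. B. Pearson \cite{BP}, limits of \emph{spatial} translates of a one-dimensional operator are reflectionless on the absolutely continuous spectrum. Their argument needs transfer matrices that map the disc into itself for $\Imag\la>0$. This fails for the evolution in time. Our main step, Proposition \ref{prop:refl}, recovers a substitute for this property near the bands of $\Sigma(P)$ from the growth rate alone. We then prove Theorem \ref{thm:main} and work out two examples.

\subsection{Notations and definitions}
We write $y=\Imag\la$, $\C_+=\{y>0\}$, and $B(\la_0,r)$ for an open disc. The Pauli matrices are $\sigma_1=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $\sigma_3=\diag(1,-1)$. For a matrix $A$ set $A^\dagger=\sigma_1\bar A\sigma_1$. The group $SU(1,1)$ consists of the matrices with $\det A=1$ and $A^\dagger=A$. It preserves the form $|v_2|^2-|v_1|^2$ and acts on the unit disc by M\"obius maps. Values on $\R$ of functions on $\C_+$ are nontangential limits.

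We use the following classical facts.
\begin{enumerate}[(F1)]
 \item (Levinson and Sj\"oberg, see \cite{Domar}.) If $\la_0\in\R$, $h\ge0$ is subharmonic on $B(\la_0,2r)$ and $h\le A|y|^{-N}$, then $h\le C_NAr^{-N}$ on $B(\la_0,r)$.
 \item (Hartogs, \cite[Theorem 4.1.9]{Hor}.) If subharmonic functions $h_k$ are locally uniformly bounded above and converge in $L^1_{\mathrm{loc}}$ to a continuous $h$, then $h_k\le h+o(1)$ locally uniformly.
 \item (Phragm\'en and Lindel\"of.) If $h\ge0$ is subharmonic on $\C$, grows at most polynomially and tends to zero on every nonreal ray from the origin, then $h=0$. Indeed, $h$ is bounded on each of finitely many narrow sectors, and hence constant.
 \item (Continuity principle, \cite[Theorem 3.1.3]{Ransford}.) A superharmonic function is continuous if its restriction to the support of its Riesz measure is continuous.
 \item If uniformly bounded harmonic functions on a rectangle or half-disc with base on $\R$ converge pointwise, then their boundary values on the base converge weakly-$*$ in $L^\infty$ to those of the limit.
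\end{enumerate}

\section{Weyl functions and global flows}

\subsection{Weyl functions}
Let $q$ be bounded and continuous. We recall some standard Weyl theory, see e.g. \cite{CG}. The function $s_+$ is analytic in $\la\in\C_+$ and solves the Riccati equation
\begin{equation}\label{ric}
 \mc R_q(s):=s_x+2i\la s-q+\bar qs^2=0.
\end{equation}
Replacing $q(x)$ by $-\bar q(-x)$ interchanges $s_+$ and $s_-$. Every solution of \eqref{ric} satisfies
\begin{equation}\label{ricmod}
 \partial_x(1-|s|^2)=-4y|s|^2-2\Real(\bar qs)(1-|s|^2).
\end{equation}
If $y\ge0$ and $|s(X)|<1$, then $s$ stays in the open disc for $x\le X$. For $y>0$ we get
\begin{equation}\label{lower}
 1-|s(x)|^2\ge\min\Big\{1-|s(X)|^2,\ \frac{2y}{2y+\|q\|_\infty}\Big\},\qquad x\le X.
\end{equation}
In that case $s\to s_+$ as $X\to\infty$, whatever the terminal values are. Hence
\begin{equation}\label{lower2}
 1-|s_\pm|^2\ge\frac{2y}{2y+\|q\|_\infty}.
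\end{equation}
The Weyl functions depend continuously on $q$ under bounded, locally uniform convergence.

For nonreal $\la$ let $\Pi(\la)$ be the projection onto the values at $x=0$ of solutions that are square integrable at $+\infty$, along the values of those that are square integrable at $-\infty$. Thus $\Pi=\frac12(1-G)$ on $\C_+$ and $\Pi(\bar\la)=\Pi(\la)^\dagger$, and \eqref{lower2} gives
\begin{equation}\label{Pi}
 \|\Pi(\la)\|\le C(1+\|q\|_\infty/|y|).
\end{equation}
Up to a constant matrix factor, $\Pi$ is a one-sided limit of the resolvent kernel on the diagonal. A real point lies outside $\spec L_q$ if and only if $\Pi$ extends analytically to a neighborhood of it.

The formal solution $\sum_{j\ge1}r_j[q]\la^{-j}$ of \eqref{ric} is given by
\begin{equation}\label{rec}
 2ir_1=q,\qquad 2ir_{j+1}=-\partial_xr_j-\bar q\sum_{l=1}^{j-1}r_lr_{j-l}.
\end{equation}
We denote its $N$-th partial sum by $R_N[q]$. The formal series for $s_-$ has the coefficients $\overline{r_j}$, which implies $G_j^\dagger=-G_j$.

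\subsection{Uniform bounds}
For almost every real $\la$ define
\[
 \rho_q(\la)=\Big|\frac{s_+-\overline{s_-}}{1-s_+s_-}\Big|\in[0,1].
\]
Up to boundary cases, this is the pseudohyperbolic distance between $s_+$ and $\overline{s_-}$. It equals $|\det(\psi_+,\sigma_1\bar\psi_-)|/|\det(\psi_-,\psi_+)|$ for $\psi_+=(s_+,1)^T$ and $\psi_-=(1,s_-)^T$. It is therefore unchanged if a matrix in $SU(1,1)$ is applied to both vectors. In particular it does not depend on $x$.

\begin{lemma}\label{lem:bounds}
Suppose that all moments $\int|\la|^N\rho_q\dd\la$, $N\ge0$, are finite. Then for each $x$ the functions $s_+$, $s_-$ and $\log(1-s_+s_-)$ have the form
\begin{equation}\label{cauchy}
 \int_\R\frac{f(x,\mu)}{\mu-\la}\dd\mu\qquad\text{with}\quad|f|\le\tfrac12\rho_q.
\end{equation}
The potential $q$ is smooth, $\|q\|_\infty\le\int\rho_q$, and
\begin{equation}\label{expand}
 \|\partial_x^Nq\|_\infty\le C_N,\qquad |s_+-R_N[q]|\le C_N|\la|^{-N}/y,
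\end{equation}
with constants that depend only on the moments. The same expansion holds for $s_-$ with conjugate coefficients.
\end{lemma}
\begin{proof}
For $|\gamma|=1$ the functions $m_+=\frac{1+\bar\gamma s_+}{1-\bar\gamma s_+}$ and $m_-=\frac{1+\gamma s_-}{1-\gamma s_-}$ have positive real part. So does
\[
 H_\gamma=\frac{m_++m_-}2=\frac{1-s_+s_-}{(1-\bar\gamma s_+)(1-\gamma s_-)}.
\]
On $\R$ we have $|\Imag(m_++m_-)|\le|m_+-\overline{m_-}|=\rho_q|m_++m_-|$, and hence $|\arg H_\gamma|\le\frac\pi2\rho_q$. By \eqref{lower2}, $H_\gamma\to1$ as $y\to\infty$. It follows that
\[
 \log H_\gamma(\la)=\frac1\pi\int_\R\frac{\arg H_\gamma(\mu)}{\mu-\la}\dd\mu.
\]
Averaging over $\gamma$ against $\gamma$, $\bar\gamma$ and $1$ gives \eqref{cauchy} for the three functions.

Now insert
\begin{equation}\label{geom}
 \frac1{\mu-\la}=-\sum_{j=1}^N\frac{\mu^{j-1}}{\la^j}+\frac{\mu^N}{\la^N(\mu-\la)}.
\end{equation}
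We obtain an expansion of $s_+$, uniform in $x$, whose coefficients are bounded by the moments. Integrating \eqref{ric} in $x$ and comparing powers of $\la$ shows that the coefficients satisfy \eqref{rec}. By induction they are smooth with bounded derivatives, and the claims follow.
\end{proof}

\subsection{The transfer matrix and the flows}
Let $V=-i(pG)_+$, where $(\cdot)_+$ is the polynomial part of the formal series. Then $V$ is traceless and $V(\bar\la)=V(\la)^\dagger$. Since $G_x=[U,G]$, equation \eqref{NLSp} is equivalent to
\begin{equation}\label{zc}
 U_t=V_x-[U,V].
\end{equation}
For a regular solution let $M(t,x,\la)$ be defined by $M_x=UM$, $M_t=VM$ and $M(0,0,\la)=1$. It is entire in $\la$, has determinant one and satisfies $M(\bar\la)=M(\la)^\dagger$.

The matrix $M(t,x,\la)M(0,x,\la)^{-1}$ and its inverse are bounded in $x$, because $V$ is. Square integrability at $\pm\infty$ is therefore preserved in time. Writing $s_\pm^0$ for the Weyl functions at $(t,x)=(0,0)$, we get for $\la\in\C_+$
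\begin{equation}\label{psi}
 \psi_+:=M\binom{s_+^0}{1}=e^{\ell_+}\binom{s_+}{1},\qquad
 \psi_-:=M\binom{1}{s_-^0}=e^{\ell_-}\binom{1}{s_-}.
\end{equation}
Here $\ell_\pm$ are continuous, analytic in $\la$, and zero at $(t,x)=(0,0)$. Since $M\in SU(1,1)$ for real $\la$, the function $\rho_{q(t)}$ does not depend on $t$. This argument also applies to any traceless $V$ with $V(\bar\la)=V(\la)^\dagger$ which solves \eqref{zc}, is bounded on strips and is analytic for $\la$ near $\R$.

\begin{proposition}\label{prop:flow}
If all moments of $\rho_{q_0}$ are finite, then \eqref{NLSp} has a unique regular solution with $q(0)=q_0$. Its $x$-derivatives are bounded on $\R^2$. With $T=|t|+|x|$ and constants independent of $(t,x)$,
\begin{gather}
 \log\|M\|\le CT(1+|\la|)^n,\qquad |\Real\ell_\pm|\le\log\|M\|+1,\label{Mbound}\\
 \ell_\pm=\pm i\big(tp(\la)+x\la\big)+O(T/|\la|)\quad\text{as }\la\to\infty\text{ on any ray in }\C_+.\label{ray}
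\end{gather}
\end{proposition}
\begin{proof}
\emph{Estimates.} For a regular solution $\rho$ is conserved, so Lemma \ref{lem:bounds} applies uniformly in $t$. This gives the bounds on $q$ and on $M$. The bound on $\Real\ell_\pm$ follows from \eqref{psi}, $|s_\pm|<1$ and $\|M^{-1}\|=\|M\|$. On a ray, \eqref{expand} gives $V=-ipG+O(|\la|^{-1})$ and $U=-i\la G+O(|\la|^{-1})$. Since $G\psi_\pm=\mp\psi_\pm$, we obtain \eqref{ray}.

\emph{Uniqueness.} For two regular solutions with the same data,
\[
 \tilde MM^{-1}=\tilde S\diag\big(e^{\tilde\ell_--\ell_-},e^{\tilde\ell_+-\ell_+}\big)S^{-1}.
\]
By \eqref{ray} and symmetry, this entire function tends to $1$ on every nonreal ray. By (F3), applied to the logarithm of its norm, it is bounded and thus equal to $1$. Hence $\tilde s_+=s_+$ and $\tilde q=q$.

\emph{Existence.} For large $\kappa$ put $\mu_j=ij\kappa$, $1\le j\le n+1$. Solve the Vandermonde system $\sum_jc_j\mu_j^{-m-1}=-p_m/2$, $0\le m\le n$. Then $c_j=O(\kappa^{n+1})$. Consider
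\begin{equation}\label{approx}
 Q_t=A+A^\dagger,\qquad A=\sum_jc_j[\sigma_3,G(\mu_j)].
\end{equation}
The identity $s_+(x)=-\int_x^\infty e^{2i\la(x'-x)}(q-\bar qs_+^2)\dd x'$ shows that $s_\pm(\mu_j)$ are Lipschitz functions of $q$ in the supremum norm on the ball of radius $1+\int\rho_{q_0}$. So \eqref{approx} is locally solvable in $C_b(\R)$.

Equation \eqref{approx} is \eqref{zc} for $V=Y(\la)+Y(\bar\la)^\dagger$, where $Y(\la)=-i\sum_jc_jG(\mu_j)/(\la-\mu_j)$. Therefore $\rho$ is conserved. By Lemma \ref{lem:bounds} the solution is global, and its $x$-derivatives are bounded uniformly in $t$ and $\kappa$. By \eqref{expand}, the right-hand sides of \eqref{approx} and \eqref{NLSp} differ by $O(\kappa^{-1})$ along this solution. The Arzel\`a-Ascoli theorem yields a regular solution as $\kappa\to\infty$.
\end{proof}

\subsection{Spectral properties of the initial data}
\begin{lemma}\label{lem:szego}
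Let $q$ be bounded and continuous, $\la_0\in\R$ and $0<r\le1$. Let $a(x,\la)$ be $C^1$ on $[0,\infty)\times B(\la_0,2r)$ and analytic in $\la$. Suppose that $|a|\le1-\delta$ and $\|\mc R_q(a)\|_{L^2(\R_+)}\le\varepsilon$ for all these $\la$. Then, at $x=0$,
\[
 \int_{\la_0-r/2}^{\la_0+r/2}-\log\Big(1-\Big|\frac{s_+-a}{1-\bar as_+}\Big|^2\Big)\dd\la\le C(\delta,\|q\|_\infty)\,r^{-1/2}\varepsilon^2.
\]
\end{lemma}
The proof is in Appendix \ref{app}. From now on we use only the following consequences of \eqref{ABC}.

\begin{proposition}\label{prop:data}
Let $q_0$ be smooth and satisfy \eqref{ABC}.
\begin{enumerate}[(S1)]
 \item The function $s_\pm^0$ extends analytically across $\R\setminus\Sigma_\pm$ and has modulus one there. The spectrum of $L_{q_0}$ is discrete in $\R\setminus(\Sigma_+\cup\Sigma_-)$.
 \item $|s_\pm^0|<1$ almost everywhere on $\Sigma_\pm$.
 \item All moments of $\rho_{q_0}$ are finite.
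\end{enumerate}
\end{proposition}
\begin{proof}
We treat the right half-line and write $b=b_+$, $q=q_0$. The left half-line is symmetric. Since $q-b\to0$ at $+\infty$, Weyl's theorem shows that the essential spectrum on the half-line lies in $\Sigma_+$. This gives (S1).

The function $\rho_b$ vanishes on $\Sigma_+$, so Lemma \ref{lem:bounds} applies to $b$. By \eqref{cauchy}, the Weyl function $s_+^b$ extends analytically across the interior of $\Sigma_+$, with bounds uniform in $x$. On compact subsets of this interior, $1-|s_+^b|^2=|1-s_+^bs_-^b|$ is bounded below, again by \eqref{cauchy}. Lemma \ref{lem:szego} thus applies on small discs with $a=s_+^b$, for which $\mc R_q(a)=b-q+(\bar q-\bar b)a^2\in L^2(\R_+)$. This gives (S2).

For (S3) fix an integer $K\ge2$ and put $N=3K$. Let $\Lambda$ be large and $r=\Lambda^{-K}$. Let $E_\Lambda$ be the set of real $\la_0$ with $\Lambda\le|\la_0|\le2\Lambda$ whose distance from all gaps of $\Sigma_\pm$ is at least $3r$. The rest of this dyadic block has measure $O(\Lambda^{1-K})$.

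For $\la_0\in E_\Lambda$, \eqref{cauchy} and \eqref{geom} show that $d=s_+^b-R_N[b]$ is $O(\Lambda^{K-N})$ on $B(\la_0,2r)$. Take $a=R_N[q]+d$. Since $\mc R_b(R_N[b]+d)=0$,
\[
 \mc R_q(a)=\mc R_q(R_N[q])-\mc R_b(R_N[b])+2d\big(\bar qR_N[q]-\bar bR_N[b]\big)+(\bar q-\bar b)d^2.
\]
The expression $\la^N\mc R_q(R_N[q])$ is a polynomial in $\la^{-1}$, $q$, $\bar q$ and their derivatives. Hence $\|\mc R_q(a)\|_{L^2(\R_+)}=O(\Lambda^{K-N})$. We apply Lemma \ref{lem:szego} on $O(\Lambda^{K+1})$ intervals covering $E_\Lambda$ and use the Cauchy-Schwarz inequality. This gives
\[
 \int_{E_\Lambda}|s_+^0-R_N[q]|\dd\la=O(\Lambda^{2K+1-N})=O(\Lambda^{1-K}).
\]
The same holds for $\overline{s_-^0}$, with the same $R_N[q]$. Where $|R_N[q]|\le\frac14$ we have $\rho_q\le C(|s_+^0-R_N[q]|+|\overline{s_-^0}-R_N[q]|)$. So the integral of $\rho_q$ over the block is $O(\Lambda^{1-K})$, and $K$ was arbitrary.
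\end{proof}

\section{The obstacle problem}

\subsection{Comparison}
\begin{lemma}\label{lem:comp}
If $u$ and $\tilde u$ solve the obstacle problem for $P$ and $P+c\la$, where $c\ge0$, then $u\le\tilde u$. In particular, solutions are unique.
\end{lemma}
\begin{proof}
Both functions are harmonic off $\R$. Consider a real point where $u>\tilde u$. If $u>0$ there, the point is not in $\Sigma_+$, so $u$ is harmonic and $\tilde u$ is superharmonic near it. Otherwise $\tilde u<0$, the point is not in $\Sigma_-$, and $\tilde u$ is harmonic and $u$ subharmonic near it. Hence $\max\{u-\tilde u,0\}$ is subharmonic on $\C$. It vanishes by (O4) and (F3).
\end{proof}

\subsection{The growth rate of the Weyl solutions}
Let $(t_k,x_k)$, $T_k$ and $P$ be as in Theorem \ref{thm:main}(ii). An index $k\ge1$ denotes evaluation at $(t_k,x_k)$. Let $\mc E=\partial\Sigma_+\cup\partial\Sigma_-$, which is a locally finite set.

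\begin{proposition}\label{prop:growth}
The obstacle problem for $P$ has a solution $u$, and
\begin{alignat}{2}
 T_k^{-1}\Real\ell_\pm^k&\to\mp u&\quad&\text{locally uniformly on }\C_+,\label{conv}\\
 T_k^{-1}\log\|M_k\|&\le|u|+o(1)&&\text{locally uniformly on }\C.\label{hartogs}
\end{alignat}
Write $u=\Imag\Omega$ on $\C_+$ with $\Omega$ analytic. Then $D=(\Omega')^2$ extends to a meromorphic function on $\C$. It is real on $\R$, and its poles are simple and lie in $\mc E$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:comp} it suffices to prove the claims along a subsequence of any given subsequence.

\emph{Step 1: The limit.} By \eqref{Mbound} the harmonic functions $T_k^{-1}\Real\ell_\pm^k$ are bounded by $C(1+|\la|)^n$. Taking determinants in \eqref{psi} gives
\[
 e^{\ell_+^k+\ell_-^k}(1-s_+^ks_-^k)=1-s_+^0s_-^0.
\]
By \eqref{lower2}, $\Real(\ell_+^k+\ell_-^k)$ is locally bounded on $\C_+$. So \eqref{conv} holds along a subsequence for some harmonic $u$, which satisfies (O4) by \eqref{ray}. We extend it by $u(\bar\la)=u(\la)$.

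\emph{Step 2: Inequalities.} We have $M_k=S_k\diag(e^{\ell_-^k},e^{\ell_+^k})(S^0)^{-1}$, and $S_k^{\pm1}$ are locally bounded on $\C_+$. Thus $T_k^{-1}\log\|M_k\|\to|u|$ off $\R$, and so in $L^1_{\mathrm{loc}}(\C)$. It follows that
\begin{equation}\label{abs}
 \Delta|u|\ge0\quad\text{on }\C\text{ in the sense of distributions.}
\end{equation}
Near $\R\setminus\Sigma_+$ the vector $\psi_+^k$ is analytic by (S1), and $|\psi_+^k(\bar\la)|=|\psi_+^k(\la)|/|s_+^0(\la)|$. The subharmonic functions $T_k^{-1}\log|\psi_+^k|$ are therefore locally bounded and converge to $-u$ in $L^1_{\mathrm{loc}}$ there. Together with the same argument for $\psi_-^k$, this gives
\begin{equation}\label{subsup}
 \Delta u\le0\quad\text{on }\C\setminus\Sigma_+,\qquad \Delta u\ge0\quad\text{on }\C\setminus\Sigma_-.
\end{equation}
On $\R$ we have $M_k\in SU(1,1)$, so $|e^{\ell_\pm^k}|^2\ge|e^{\ell_\pm^k}|^2(1-|s_\pm^k|^2)=1-|s_\pm^0|^2$. By (S2) and (F5), the boundary values of $u$ satisfy
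\begin{equation}\label{signs}
 u\le0\quad\text{a.e. on }\Sigma_+,\qquad u\ge0\quad\text{a.e. on }\Sigma_-.
\end{equation}

\emph{Step 3: Continuation across $\R\setminus\mc E$.} Write $\Omega'=\partial_2u+i\partial_1u$, where $\partial_1$ and $\partial_2$ are the derivatives in $\Real\la$ and $\Imag\la$. Let $J$ be a component of $\R\setminus\mc E$.

If $J\subset\Sigma_+\cap\Sigma_-$, then $u=0$ on $J$, and $\Omega'$ continues analytically with real values on $J$. If $J$ meets neither set, then $u$ is harmonic across $J$ and even, and $\Omega'$ continues with imaginary values on $J$. By symmetry it remains to consider $J\subset\Sigma_-\setminus\Sigma_+$.

Near such a $J$ we take the superharmonic representative of $u$. It is nonnegative on $J$ by \eqref{signs}. On the open set $\{u>0\}$ it is harmonic by \eqref{abs}. Its Riesz measure is thus supported in $J\cap\{u=0\}$, and $u$ is continuous by (F4).

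For small real $h$ the function $|u(\cdot+h)-u|$ is subharmonic near compact parts of $J$. Indeed, at a real point where it is positive, the larger of the two terms is positive and hence harmonic, while the smaller is superharmonic. A bounded superharmonic function lies in $H^1_{\mathrm{loc}}$. The mean value inequality now gives $|u(\cdot+h)-u|\le C|h|$ locally.

So $\Imag\Omega'$ is locally bounded up to $J$. By the theorem of M. Riesz, $\Omega'$ lies locally in the Hardy space $H^2$. Almost everywhere on $J$ we have $\partial_1u=0$ where $u=0$, and $\partial_2u=0$ where $u>0$. Hence $D$ lies locally in the Hardy space $H^1$ and has real boundary values. It continues across $J$ by reflection.

In all three cases, $u=0$ on any subinterval of $J$ where $D>0$.

\emph{Step 4: The edges.} Let $e\in\mc E$. Since $u$ is locally bounded, $|D|\le Cy^{-2}$ near $e$. Applying (F1) on discs centered on $\R$ with $e$ on their boundary gives $|D|\le C|\la-e|^{-2}$.

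Suppose that $D\sim c(\la-e)^{-2}$ with $c\ne0$. If $c<0$, then $u$ is logarithmically unbounded. If $c>0$, then $u$ is $\pm\sqrt c\arg(\la-e)$ plus a continuous function on $\overline{\C_+}$, so it jumps at $e$. But then $D>0$, and hence $u=0$, on both sides of $e$. Both cases are impossible, so the pole is at most simple.

Consequently $u$ is continuous on $\C$. Now (O1) and (O2) follow from \eqref{subsup} and \eqref{signs}. They combine with \eqref{abs} to give (O3). Finally \eqref{hartogs} follows from (F2).
\end{proof}

\subsection{Proof of Theorem \ref{thm:obstacle}}
\begin{proof}[Proof of (i)]
Every nonconstant $P$ occurs in Proposition \ref{prop:growth}, up to an irrelevant constant term and a positive factor, for some flow and some datum obtained by gluing $b_-$ to $b_+$. This gives existence, and Lemma \ref{lem:comp} gives uniqueness.

The function $D$ is not identically zero, by (O4). The measure $\Delta u$ has the density $2\Real\Omega'$ on $\R$. Therefore $\Sigma(P)$ is the closure of $\{\la\in\R:D(\la)>0\}$. The inclusions follow from Step 3 above. In each gap $u$ is real analytic and not constant. At an endpoint $\la_i$ of a gap it behaves like a nonzero multiple of $|\la-\la_i|^{m+1/2}$ for an integer $m\ge0$. So its zeros in the gaps do not accumulate.
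\end{proof}

\begin{proof}[Proof of (ii)]
Here $u=0$ for large real $\la$. By reflection and (O4), $\Omega$ is meromorphic at infinity and $\Omega'=P_\xi'+O(\la^{-2})$. So $D$ is rational. If it has $h\le2g_++2g_-$ poles, then it has $2(n-1)+h$ zeros.

The poles are simple, so they are among the $2g$ edges of $\Sigma(P_\xi)$. The other $2g-h$ edges are zeros. Each gap contains a critical point of $u|_\R$, which is a zero of $D=-(\partial_1u)^2$ of order at least two. Hence $2(n-1)+h\ge4g-h$, which is the bound on $g$.

All zeros of $D$ other than the edges have even order, so $\Omega'=N/\sqrt W$ for a polynomial $N$. Since $u$ vanishes at all edges, $\Omega'$ has integral zero over each gap. Thus $N=N_p+\xi N_\la$. If $\la_i\notin\mc E$, then $D$ has no pole at $\la_i$, and so $N(\la_i)=0$. The polynomial $N_\la$ has degree $g$ and a zero in each open gap. Hence $N_\la(\la_i)\ne0$ and $v_i=\xi$.
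\end{proof}

\subsection{Exceptional velocities}
\begin{lemma}\label{lem:count}
Each real point belongs to $F(P_\xi)$ for at most one $\xi$. The set $F(P_\xi)$ is nonempty for at most countably many $\xi$.
\end{lemma}
\begin{proof}
Write $u^\xi=u_{P_\xi}$. For $\xi<\xi'$ the difference $d=u^{\xi'}-u^\xi$ is nonnegative by Lemma \ref{lem:comp}. It is positive off $\R$, because it is harmonic there and not identically zero. A point of $F(P_\xi)\cap F(P_{\xi'})$ would be a zero of $d$ near which $d$ is harmonic. This is impossible, which proves the first claim.

In particular, the points of $\mc E$ and the eigenvalues outside $\Sigma_+\cup\Sigma_-$ account for only countably many $\xi$. Any other $\la_0\in F(P_\xi)$ is interior to one of $\Sigma_\pm$ and lies outside the other. Suppose that $\la_0\in\Sigma_-\setminus\Sigma_+$. Choose an open interval $J\ni\la_0$ with rational endpoints in $\Sigma_-\setminus(\Sigma_+\cup\Sigma(P_\xi))$. For $\xi'>\xi$ the function $d$ is superharmonic near $J$, so it is positive there. Hence $u^{\xi'}>u^\xi\ge0$ on $J$. Thus $\xi$ is the largest velocity for which $u^\xi$ has a zero in $J$, and it is determined by $J$. The other case is symmetric.
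\end{proof}

\section{Local limits}
We keep the notation of Proposition \ref{prop:growth} and assume that $q(t_k,x_k+\cdot)\to q_\infty$. Then $s_\pm^k\to s_\pm^\infty$ on $\C_+$, where $s_\pm^\infty$ are the Weyl functions of $q_\infty$ at $x=0$.

\subsection{The limit is reflectionless on the bands}
\begin{proposition}\label{prop:refl}
We have $s_+^\infty=\overline{s_-^\infty}$ almost everywhere on $\Sigma(P)$.
\end{proposition}
\begin{proof}
It suffices to consider a compact interval $I\subset\R\setminus\mc E$ on which $D>0$. There $\Omega'$ is real and has a constant sign. Exchanging the two components of all vectors exchanges the signs $\pm$ and replaces $u$ by $-u$. We may therefore assume that $\Omega'<0$ on $I$.

Then $\Delta u<0$ on $I$, so $I\subset\Sigma_-$ by (O2). By (S2), $|s_-^0|<1$ almost everywhere on $I$. Moreover there are $c_0,C_0>0$ with
\begin{equation}\label{linear}
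 -C_0y\le u(\la)\le-c_0y\qquad\text{for }\Real\la\in I\text{ and small }y\ge0.
\end{equation}
After shrinking $I$ slightly, we may assume that $1-s_+^0s_-^0$ has nonzero boundary values at both endpoints. Fix $\delta>0$, and let $I_\delta$ be the set of points of $I$ at distance at least $\delta$ from the endpoints. Choose $h>0$ so small that \eqref{linear} holds for $y\le h$ and
\begin{equation}\label{h}
 h<c_0,\qquad h^2+2C_0h<\delta^2.
\end{equation}

Fix $w$ in the open unit disc, and let $X=(X_1,X_2)^T=M_k(w,1)^T$. By \eqref{psi},
\begin{equation}\label{X}
 X=\frac{(1-ws_-^0)\,\psi_+^k+(w-s_+^0)\,\psi_-^k}{1-s_+^0s_-^0}.
\end{equation}
The main point is the following claim:
\begin{equation}\label{claim}
 |X_1|<2|X_2|\quad\text{on }I_\delta+i(0,h)\text{ for all large }k.
\end{equation}

\emph{Step 1: Two functions with positive real part.} Define
\[
 \mc K(s,\phi)=\frac{(1-\bar ws)(1-w\phi)}{1-s\phi}
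 =(1-|w|^2)\Big(1-\frac{s-w}{1-\bar ws}\cdot\frac{\phi-\bar w}{1-w\phi}\Big)^{-1}.
\]
The second formula shows that $\Real\mc K\ge m:=\frac12(1-|w|^2)$ whenever $|s|,|\phi|\le1$ and $s\phi\ne1$. For $|c|\le\frac12$ consider the analytic functions on $\C_+$
\[
 K^0=\mc K(s_+^0,s_-^0),\qquad K=(1-\bar ws_+^0)\,\frac{X_2-cX_1}{e^{\ell_+^k}(1-cs_+^k)}.
\]
We have $\Real K^0\ge m$ on $\C_+$ and almost everywhere on $\R$. By \eqref{lower2} and \eqref{Mbound}, $|K^0|\le C/y$ for $y\le h$, and $|K|\le C\|M_k\|^2$.

For real $\la$ the vector $M_k^{-1}(1,c)^T$ is a multiple of $(1,\phi)^T$ with $|\phi|<1$. The fraction in $K$ is a quotient of the determinants of $(1,c)^T$ with $X$ and with $\psi_+^k$. Therefore $K=\mc K(s_+^0,\phi)$, and $\Real K\ge m$ almost everywhere on $\R$. Finally, \eqref{X} gives
\begin{equation}\label{diff}
 K-K^0=\frac{(1-\bar ws_+^0)(w-s_+^0)}{1-s_+^0s_-^0}\cdot\frac{s_-^k-c}{1-cs_+^k}\;e^{\ell_-^k-\ell_+^k}.
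\end{equation}

\emph{Step 2: Proof of \eqref{claim}.} Let $\la_1\in I_\delta+i(0,h)$ and define
\[
 \chi(\la)=\exp\big(-T_k(\la-\la_1)(\la-\bar\la_1)\big),\qquad \Phi=(1-\chi)K^0+\chi K.
\]
Then $\chi(\la_1)=1$ and $0<\chi\le1$ on $\R$. On the rectangle $\mc Q=I+i(0,h)$,
\[
 |\chi(\la)|\le\exp\big(T_kh^2-T_k(\Real\la-\Real\la_1)^2\big).
\]
We estimate $\Real\Phi$ on the boundary of $\mc Q$. On the base, $\Phi$ is a convex combination of $K^0$ and $K$, so $\Real\Phi\ge m$ almost everywhere. On the other sides we use $\Real\Phi\ge m-|\chi(K-K^0)|$.

On the top side, \eqref{diff}, \eqref{conv} and \eqref{linear} give
\[
 |\chi(K-K^0)|\le\exp\big(T_k(h^2-2c_0h+o(1))\big).
\]
On the vertical sides $K^0$ is bounded, by the choice of the endpoints. There \eqref{hartogs} and \eqref{linear} give
\[
 |\chi(K-K^0)|\le\exp\big(T_k(h^2-\delta^2+2C_0h+o(1))\big).
\]
By \eqref{h}, both bounds tend to zero, uniformly in $\la_1$ and $c$.

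For fixed $k$ the harmonic function $\Real\Phi$ is bounded below on $\mc Q$. Indeed, $K$ is bounded, and $1-\chi$ differs from a nonnegative number by $O(y)$, while $\Real K^0\ge0$ and $|K^0|\le C/y$. The minimum principle therefore applies and yields
\[
 \Real K(\la_1)=\Real\Phi(\la_1)\ge m-o(1)>0.
\]
Thus $X_2(\la_1)\ne cX_1(\la_1)$ for all $|c|\le\frac12$. This is \eqref{claim}.

\emph{Step 3: Conclusion.} From here on we follow the idea of \cite{BP,Remling1}. By \eqref{claim} the functions $f_w^k=X_1/X_2$ are analytic and uniformly bounded on $I_\delta+i(0,h)$. In \eqref{X} the term with $\psi_+^k$ dominates, by \eqref{conv} and \eqref{linear}. So $f_w^k\to s_+^\infty$ pointwise there. By (F5),
\begin{equation}\label{weak}
 f_w^k\rightharpoonup s_+^\infty,\qquad s_-^k\rightharpoonup s_-^\infty\qquad\text{weakly-$*$ in }L^\infty(I_\delta).
\end{equation}
For real $\la$ the map $w\mapsto f_w^k(\la)$ is an automorphism of the disc. It sends $\overline{s_-^0}$ to $\overline{s_-^k}$, because $M_k^\dagger=M_k$. It preserves the pseudohyperbolic distance $d(w,w')=|w-w'|/|1-\bar ww'|$. Hence
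\[
 |f_w^k-\overline{s_-^k}|\le2\varepsilon\qquad\text{on }A_w=\{\la\in I_\delta:d(w,\overline{s_-^0(\la)})<\varepsilon\}.
\]
By \eqref{weak}, $|s_+^\infty-\overline{s_-^\infty}|\le2\varepsilon$ almost everywhere on $A_w$. Since $|s_-^0|<1$ almost everywhere on $I$, countably many of the sets $A_w$ cover $I_\delta$ up to a null set. We let $\varepsilon\to0$ and then $\delta\to0$.
\end{proof}

\subsection{The spectrum of the limit}
\begin{proposition}\label{prop:spec}
Let $\la_0\in\R$. If $u(\la_0)\ne0$ or $\la_0\notin\spec L_{q_0}$, then $\la_0\notin\spec L_{q_\infty}$.
\end{proposition}
\begin{proof}
The projections of the translated potentials are $\Pi_k=M_k\Pi^0M_k^{-1}$, where $\Pi^0$ belongs to $q_0$. They converge to $\Pi_\infty$ off $\R$, and by \eqref{Pi} they are bounded by $C/|y|$ near $\la_0$.

If $\la_0\notin\spec L_{q_0}$, then all $\Pi_k$ are analytic on a fixed disc around $\la_0$. They form a normal family by (F1). So $\Pi_\infty$ extends analytically to $\la_0$.

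Now let $u(\la_0)>0$, the other sign being symmetric. Then $\la_0\notin\Sigma_+$, and $\psi_+^0=(s_+^0,1)^T$ is analytic on a small disc $B$ around $\la_0$. It spans the range of $\Pi^0$ on both halves of $B$. By Step 2 of the proof of Proposition \ref{prop:growth} and (F2), we may assume that $\psi_+^k\to0$ uniformly on $B$.

The projection $\Pi'v=v_2\psi_+^0$ is analytic on $B$. The difference $\Pi^0-\Pi'$ annihilates $\psi_+^0$ and has its range in the span of $\psi_+^0$. It therefore equals $\beta\,\psi_+^0\det(\psi_+^0,\cdot)$ for a scalar function $\beta$ with $|\beta|\le C/|y|$. Consequently
\[
 M_k\Pi'M_k^{-1}=\Pi_k-\beta\,\psi_+^k\det(\psi_+^k,\cdot).
\]
The left-hand side is analytic on $B$. The right-hand side is bounded by $C/|y|$ and converges to $\Pi_\infty$ off $\R$. By (F1), $\Pi_\infty$ again extends analytically to $\la_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
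\begin{proof}
Part (i) follows from Propositions \ref{prop:data} and \ref{prop:flow}.

For (ii), the limit is reflectionless on $\Sigma(P)$ by Proposition \ref{prop:refl}. Since $s_+^\infty s_-^\infty\ne1$ almost everywhere, we get $|s_\pm^\infty|<1$ almost everywhere on $\Sigma(P)$. Outside the spectrum these functions are unimodular, so $\Sigma(P)\subset\spec L_{q_\infty}$. The other inclusion is Proposition \ref{prop:spec}.

Part (iii) follows from Lemma \ref{lem:count}, (ii) and precompactness, since $u_{cP}=cu_P$ for $c>0$.

For (iv), let $\psi_*$ be an eigenfunction of $L_{q_0}$ for $\la_*$. Then $\psi(t,\cdot)=M(t,\cdot,\la_*)\psi_*(0)$ is square integrable, and hence an eigenfunction of $L_{q(t)}$. Let $x_*(t)$ be a point where $|\psi(t,\cdot)|$ is maximal, and let $q_\infty$ be a limit of $q(t_k,x_*(t_k)+\cdot)$ with $t_k\to\infty$. Normalizing the eigenfunctions at their maxima and passing to the limit, we obtain a bounded nonzero solution of $L_{q_\infty}\psi=\la_*\psi$. Cutting it off shows that $\la_*\in\spec L_{q_\infty}$.

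By (ii), $\la_*$ is an isolated point of this spectrum, and so an eigenvalue. Moreover $u_P(\la_*)=0$ for the polynomial $P$ of any limiting direction of $(t_k,x_*(t_k))$.

The directions $P=\pm\la$ cannot occur. Indeed, comparison with the zero solution gives $u_\la\ge0\ge u_{-\la}$. Both functions are harmonic and not identically zero on $\C\setminus(\Sigma_+\cup\Sigma_-)$, so neither vanishes at $\la_*$. Thus $x_*(t)/t$ stays bounded, and each of its limit points $\xi$ satisfies $\la_*\in F(P_\xi)$. By Lemma \ref{lem:count} there is only one such $\xi$.
\end{proof}

\subsection{Two examples}
We take $p=2\la^2$, that is, equation \eqref{NLS}. If $\Sigma(P_\xi)$ has the single gap $(\alpha,\beta)$, then up to a real constant
\begin{equation}\label{onegap}
 \Omega=(2\la+\xi+\alpha+\beta)\sqrt{(\la-\alpha)(\la-\beta)}.
\end{equation}
On the gap, $u$ has the sign of the linear factor.

\textbf{Expansion into vacuum.}
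Let $b_-=1$ and $b_+=0$, so that $\Sigma_-=\R\setminus(-1,1)$ and $\Sigma_+=\R$. For $-2<\xi<4$ take $\alpha=-1$ and $\beta=(1-\xi)/3$. Then $\Omega=2(\la-\beta)^{3/2}(\la+1)^{1/2}$. We have $u<0$ on $(-1,\beta)$, $u=0$ on the rest of $\R$, and $\Omega'>0$ on $(\beta,1)$. So (O1)--(O4) hold and $F(P_\xi)$ is empty. For all smooth data with \eqref{ABC} we conclude that
\[
 \lim_{t\to\infty}|q(t,\xi t)|=\frac{4-\xi}6,\qquad-2<\xi<4.
\]

\textbf{A dispersive shock wave.}
Let $b_+=1$ and $b_-=Ae^{2i(A-1)x}$ with $A>1$. The gaps of $\Sigma_+$ and $\Sigma_-$ are $(-1,1)$ and $(1-2A,1)$. We claim that $\Sigma(P_\xi)$ has exactly two gaps when
\begin{equation}\label{dsw}
 2A<\xi<2\,\frac{8A^2-8A+1}{2A-1}.
\end{equation}
By Theorem \ref{thm:obstacle}, the only other possibility is a single gap $(\alpha,1)$ with $1-2A\le\alpha\le-1$. We exclude it using \eqref{onegap}.

If $1-2A<\alpha<-1$, then $\alpha\notin\mc E$, so the linear factor vanishes at $\alpha$. Then $u>0$ on $(\alpha,-1)$, contrary to (O1). If $\alpha=1-2A$, then $u(-1)\le0$ forces $\xi\le2A$. If $\alpha=-1$, then (O2) requires $\Omega'\ge0$ on $(1-2A,-1)$, that is, $\xi\ge2/\la-4\la$ there. Letting $\la\to1-2A$ contradicts the upper bound in \eqref{dsw}.

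So every solution converges to a family of cnoidal waves along all but countably many of the rays \eqref{dsw}. The two endpoints in \eqref{dsw} are the edge speeds predicted in \cite{GKr}.

\appendix
\section{Proof of Lemma \ref{lem:szego}}\label{app}
Write $e=\mc R_q(a)$ and $f^\#(\la)=\overline{f(\bar\la)}$. Constants depend only on $\delta$ and $\|q\|_\infty$. For $X>0$ and $\la\in B(\la_0,2r)$ with $y\ge0$, let $s$ solve \eqref{ric} on $[0,X]$ with $s(X)=a(X)$. It is analytic in $\la$ up to the real axis, and $1-|s|^2\ge cy$ by \eqref{lower}.

\emph{Step 1: An $L^2$ bound.} The difference $v=s-a$ satisfies $v_x=-e-(2i\la+\bar qs+\bar qa)v$. Put
\[
 \omega=\frac{|v|}{\sqrt{(1-|s|^2)(1-|a|^2)}}.
\]
We use \eqref{ricmod} for $s$, and its analogue for $a$, which has the additional term $-2\Real(\bar ae)$. The terms with $q$ cancel. Where $v\ne0$ we obtain
\[
 \partial_x\log\omega\ge2y-\frac{|e|}{|v|}-C|e|.
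\]
Since $|v|\le2$ and $\omega\le Cy^{-1/2}|v|$, it follows that $\omega_x\ge2y\omega-Cy^{-1/2}|e|$ almost everywhere. As $\omega(X)=0$, Young's inequality gives
\begin{equation}\label{L2}
 \|s-a\|_{L^2(0,X)}\le\|\omega\|_{L^2(0,X)}\le Cy^{-3/2}\varepsilon.
\end{equation}

\emph{Step 2: A harmonic function.} Let $\tilde s=(s-a)/(1-a^\#s)$ and $\nu=1-aa^\#$. Both $|\nu|$ and $|1-a^\#s|$ are at least $\delta$. A computation gives
\[
 \tilde s_x=i\vartheta\tilde s-\frac e\nu+\frac{e^\#}\nu\tilde s^2,\qquad
 i\vartheta=-2i\la+qa^\#-\bar qa+\frac{ae^\#-a^\#e}\nu.
\]
For real $\la$ the function $\vartheta$ is real, and so $\partial_x\log(1-|\tilde s|^2)=2\Real(e^\#\tilde s/\nu)$. Define
\[
 H(\la)=2\Real\int_0^X\frac{e^\#\tilde s}\nu\dd x.
\]
This function is harmonic in the upper half of $B(\la_0,2r)$ and continuous up to the real axis. Since $\tilde s(X)=0$, its boundary values are
\[
 H=-\log(1-|\tilde s(0,\la)|^2)\ge0.
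\]
By \eqref{L2}, $|H|\le C\varepsilon^2y^{-3/2}$.

The negative part of $H$, extended by zero to the lower half of the disc, is subharmonic. By (F1), $H+C\varepsilon^2r^{-3/2}$ is positive in the upper half of $B(\la_0,r)$. Its value at $\la_0+ir/2$ is $O(\varepsilon^2r^{-3/2})$. The Poisson formula for the half-disc yields
\[
 \int_{\la_0-r/2}^{\la_0+r/2}-\log(1-|\tilde s(0,\la)|^2)\dd\la\le Cr^{-1/2}\varepsilon^2.
\]

\emph{Step 3: The limit.} As $X\to\infty$, the bounded analytic functions $\tilde s(0,\cdot)$ converge to $(s_+-a)/(1-a^\#s_+)$. By (F5) their boundary values converge weakly. The function $z\mapsto-\log(1-|z|^2)$ is convex, so the bound passes to the limit. \qed

\end{document}
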